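\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\dd}{\,\mathrm d}

\title[Unique continuation with measurable coefficients]{Quantitative unique continuation for planar elliptic systems with measurable coefficients and applications to periodic operators}
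\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the vanishing order of solutions to weakly coupled elliptic systems in the plane whose scalar leading part has merely bounded measurable coefficients. For every ellipticity ratio, the bound is linear in the size of a matrix potential and sublinear in the size of a real scalar potential. This yields strong unique continuation for complex potentials. It also implies that two-dimensional periodic elliptic operators with real bounded measurable coefficients have purely absolutely continuous spectrum. As a further application, we derive a spectral inequality on planar Lipschitz domains.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{vanishing order estimate} for a solution $G$ of an elliptic equation is a lower bound
\[
\sup_{B(0,r)}|G|\geq (r/2)^{E}\sup_{B(0,1)}|G|,\quad 0<r\leq1,
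\]
in which $E$ is controlled by the coefficients and by the growth of $G$ at unit scale. The finiteness of $E$ gives strong unique continuation. Its dependence on the potential limits how fast solutions can decay at infinity and how small sums of eigenfunctions can be on an open set. We study such estimates in two dimensions for
\begin{equation}\label{eq:L}
L=\Div(A\nabla\,\cdot\,),\quad A\text{ real, symmetric and measurable},\quad \Lambda^{-1}\leq A\leq\Lambda .
\end{equation}

For this class, the known route to unique continuation is to turn one real solution into a quasiregular map \cite{BN,Al}. The resulting change of variables depends on the solution and distorts distances by a power that grows with $\Lambda$. Two questions have, as far as we know, remained open.
\begin{enumerate}
\item[(a)] Does unique continuation hold for $Lu=Vu$ when $V$ is bounded and complex-valued, or matrix-valued?
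\item[(b)] If $A$ and a real bounded $V$ are periodic, is the spectrum of $-L+V$ purely absolutely continuous? See \cite{BS,KL,Ku2} for the history of this problem.
\end{enumerate}
In dimension three, both answers are negative even for H\"older continuous $A$ \cite{Pl,Fi}. We show that in the plane both are positive.

One step of our proof adapts the scheme used by Alphonse and Seelmann \cite{AS} for the Shubin operators, which goes back to Kovrijkine \cite{Ko}; see also \cite{ES}. One covers the relevant region by balls of variable radius, discards by a summation argument the \emph{bad} balls on which the local growth is too large, and proves a scale-invariant estimate on the \emph{good} ones. In \cite{AS}, the radii are prescribed by the sensor set and the local estimate comes from analyticity. Here, the radii are prescribed by a Carleman weight and the local estimate comes from anti-concentration of a random projection $a\cdot G$. The passage to good balls leaves essentially one relevant scale at each point, and this makes the cost of the randomization summable.

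We also borrow Carleman's $\bar\partial$-inequality \cite{Ca}, the use of weights with many poles \cite{DF}, and the principle, exploited in \cite{LMNN}, that a real potential is harmless wherever the weight is steep.

\subsubsection*{Outline of the work}
The results are stated and compared with the literature in Section~\ref{sec:results}. Section~\ref{sec:proof} contains the proof of the vanishing order estimate, and Section~\ref{sec:appl} those of its consequences. A sublevel set estimate needed for the weight is proved in Appendix~\ref{sec:app}.

\subsubsection*{Notations}
We identify $\RR^2$ with $\CC$ and write $B_r=B(0,r)$. The concentric dilate of a disc or square $D$ by a factor $R$ is $RD$, the side of a square $Q$ is $\ell_Q$, and $\fint$ denotes an average. For a function $\psi$ we put $\psi^*(z,t)=\max_{\overline B(z,t)}\psi$. Unless stated otherwise, $c,C>0$ depend only on $\Lambda$, and $X\approx Y$ means $cX\leq Y\leq CX$. Equations are understood in the weak sense.

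\section{Statement of the main results}\label{sec:results}

\subsection{Unique continuation for systems}
The operator $L$ acts componentwise on vector-valued functions.

\begin{thm}\label{thm:main}
There are $\kappa>3$, $\tau\in(0,1/2)$ and $C>0$, depending only on $\Lambda$, with the following property. Let $\lambda,\delta\geq0$, let $q$ be real and measurable with $|q|\leq\lambda$, and let $G\in H^1(B_\kappa;\RR^n)$ be bounded and satisfy
\begin{equation}\label{eq:ineq}
|LG+qG|\leq\delta|G| .
\end{equation}
If $G\not\equiv0$ on $B_1$, then
\begin{equation}\label{eq:main}
\sup_{B_r}|G|\geq(r/2)^{CE}\sup_{B_\kappa}|G|,\quad0<r\leq1,
\end{equation}
where
\[
E=1+\delta+\lambda^{1-\tau}+\cN+\log n\quad\text{and}\quad\cN=\log\frac{\sup_{B_\kappa}|G|}{\sup_{B_1}|G|}.
\]
\end{thm}

Part $(i)$ of the following consequence answers question (a).

\begin{cor}\label{cor:ucp}
$(i)$ Let $\Omega\subset\RR^2$ be a domain, $V\in L^\infty_{\rm loc}(\Omega;\CC^{n\times n})$, and let $u\in H^1_{\rm loc}(\Omega;\CC^n)$ solve $Lu=Vu$. If $u$ vanishes to infinite order at a point, then $u\equiv0$.

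$(ii)$ If $G\not\equiv0$ is bounded and satisfies \eqref{eq:ineq} on $\RR^2$ with $q$ real and bounded, then there is $C'>0$ such that, for all large $|x|$,
\[
\sup_{B(x,1)}|G|\geq\exp\bigl(-C'(\delta|x|^2+|x|^{2-2\tau})\log|x|\bigr).
\]
\end{cor}

\begin{rk}
For real scalar equations, $(i)$ is contained in Alessandrini's theorem \cite{Al}; see \cite{Zh} for recent quantitative results with measurable $A$. For complex potentials, $(i)$ is classical when $A$ is Lipschitz continuous, see \cite{KT}. For vector-valued Beltrami equations with rough coefficients, uniqueness can fail \cite{Ro}.

When $L=\Delta$, the optimal powers of $|x|$ in $(ii)$ are $4/3$ for complex potentials \cite{Me,BK} and $1$ for real ones \cite{LMNN}. We do not claim that our powers are optimal in the class \eqref{eq:L}. What matters below is that the power for real potentials is less than $2$ for every $\Lambda$.
\end{rk}

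\subsection{Periodic operators}
From now on, $\varrho$ is a measurable function with $\Lambda^{-1}\leq\varrho\leq\Lambda$, and operators are defined by their quadratic forms in $L^2(\varrho\dd x)$. The next result answers question (b).

\begin{thm}\label{thm:ac}
Let $A$, $\varrho$ and $V\in L^\infty(\RR^2;\RR)$ be periodic with respect to a lattice in $\RR^2$. Then $H=\varrho^{-1}(-L+V)$ has purely absolutely continuous spectrum.
\end{thm}

\begin{rk}
Thomas' theorem \cite{Th} for periodic Schr\"odinger operators was extended to smooth planar metrics by Morame \cite{Mo}. By means of isothermal coordinates, the regularity assumptions were later reduced, see \cite{KL,Sh}, but some differentiability of $\det A$ is retained there. Friedlander's approach \cite{Fr} requires a reflection symmetry. Theorem~\ref{thm:ac} covers, for instance, the operator $-\Div(\epsilon^{-1}\nabla\,\cdot\,)$ of a two-dimensional photonic crystal with inclusions of arbitrary shape and contrast.
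\end{rk}

\subsection{A spectral inequality}
Let $\cE_\lambda(H)$ denote the spectral subspace of $H$ for $(-\infty,\lambda]$.

\begin{thm}\label{thm:spec}
Let $\Omega\subset\RR^2$ be a bounded Lipschitz domain, let $H=-\varrho^{-1}L$ on $\Omega$ with Dirichlet or Neumann conditions, and let $\omega\subset\Omega$ be open and non-empty. There is $C'>0$ such that
\[
\|f\|_{L^2(\Omega)}\leq e^{C'\lambda\log\lambda}\|f\|_{L^2(\omega)},\quad f\in\cE_\lambda(H),\ \lambda\geq2 .
\]
\end{thm}

\begin{rk}
The constant $e^{C'\sqrt\lambda}$ is available for Lipschitz coefficients on sufficiently smooth domains \cite{BM}, and for measurable coefficients in dimension one \cite{AE,Zh}. A spectral inequality with constant $e^{C'\lambda^\eta}$, $\eta<1$, implies null-controllability in every positive time \cite[Theorem~2.8]{NTTV}. Hence $\partial_tf+H^sf=h\mathbf 1_\omega$ is null-controllable for all $s>1$. Our estimate does not reach the heat equation, $s=1$.
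\end{rk}

\section{Proof of the vanishing order estimate}\label{sec:proof}

Three large constants $M$, $M'$, $\lambda_0$ will be fixed in this order, depending only on $\Lambda$. The constants $c,C$ do not depend on them, while $C_M$ may depend on $M$. Enlarging $\delta$ and $\lambda$, which multiplies $E$ by at most a constant, we assume that
\[
\delta\geq1,\quad\lambda\geq\lambda_0(\delta+\cN+\log n),\quad\text{so that}\quad k:=M'E\leq\lambda .
\]
The function $G$ is continuous. We normalize $\sup_{B_\kappa}|G|=1$ and pick $x_*\in\overline B_1$ with $|G(x_*)|=e^{-\cN}$. We may assume $|x_*|\geq r$, since \eqref{eq:main} is trivial otherwise.

\subsection{Some tools}
Let $K=2\Lambda$, and let $\Phi$ be a $K$-quasiconformal homeomorphism of $\CC$ fixing $0$ and $1$. We recall from \cite[Chapters 3 and 13]{AIM} that $\Phi$, and likewise $\Phi^{-1}$, satisfies
\begin{equation}\label{eq:qs}
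\frac{|\Phi(x)-\Phi(y)|}{|\Phi(x)-\Phi(y')|}\leq C\max(t^K,t^{1/K}),\quad t=\frac{|x-y|}{|x-y'|}.
\end{equation}
On each fixed disc, both maps are uniformly $1/K$-H\"older continuous, and $|\Phi^{-1}(F)|\leq C|F|^{1/K}$ for its measurable subsets $F$. We can thus fix $R_0\geq1$, $\kappa$ and $r_0=cr^K$, independently of $\Phi$, such that
\[
B_{4r_0}\subset\Phi(B_r),\quad\Phi(B_1)\subset B_{R_0},\quad B_{8R_0}\subset\Phi(B_{\kappa-2}).
\]
We work on the annuli $\cA=\{r_0/2\leq|z|\leq6R_0\}$ and $\cC=\{3r_0\leq|z|\leq3R_0\}$.

For real compactly supported $v\in H^2$ and real $\psi$ smooth near the support of $v$, we have
\begin{equation}\label{eq:carleman}
2\int\Delta\psi\,|\nabla v|^2e^{2\psi}\leq\int|\Delta v|^2e^{2\psi}.
\end{equation}
Indeed, $T=\bar\partial-\bar\partial\psi$ satisfies $T^*T\geq[T^*,T]=\Delta\psi/2$, and we apply this to $e^\psi\partial v$.

\begin{lem}\label{lem:riesz}
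If $\psi$ is smooth and subharmonic near $\overline B(z,16t)$ and $\psi^*(z,16t)\leq\psi^*(z,t)+13$, then
\[
\int_{B(z,4t)}\Delta\psi+t\fint_{B(z,t)}|\nabla\psi|+\frac1t\int_{2t}^{3t}\max_{|\zeta-z|=t'}|\psi(\zeta)-\psi^*(z,t)|\dd t'\leq C_0
\]
with an absolute constant $C_0$.
\end{lem}

\begin{proof}
The function $\psi^*(z,16t)-\psi$ is non-negative and superharmonic on $B(z,16t)$, and at most $13$ at some point of $\overline B(z,t)$. In its Riesz decomposition, the harmonic part and the mass are therefore bounded on $B(z,8t)$. The estimates follow by integrating the kernel, using $|\zeta-\zeta'|\geq|t'-|\zeta'-z||$ for the last one.
\end{proof}

The next statement is proved in Appendix~\ref{sec:app}.

\begin{lem}\label{lem:sublevel}
There are absolute constants $\varepsilon,C>0$ such that, if $\psi$ is smooth on a closed square $Q_0$ and $\Delta\psi\geq m>0$ there, then
\[
|\{z\in Q_0:|\nabla\psi(z)|\leq t\}|\leq C|Q_0|\biggl(\frac{t}{m^2|Q_0|}\fint_{Q_0}|\nabla\psi|\biggr)^{\varepsilon},\quad t>0 .
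\]
\end{lem}

We set $\beta=1/(100K)$, $c_0=\min(2\beta,\varepsilon/10)$ and $\tau=c_0/(4K)$.

\subsection{A random projection}\label{ssec:random}
For $a\in\RR^n$, let $u=a\cdot G$ and $w=\delta^{-1}a\cdot(LG+qG)$, so that $Lu=\delta w-qu$. For $x\in B_{\kappa-1}$, define
\[
r_G(x)=\sup\Bigl\{t\leq\min(1,|x|):\ \sup_{B(x,t)}|G|\leq2\inf_{B(x,t)}|G|\Bigr\},
\]
with $r_G(x)=0$ if no $t>0$ qualifies. This function is $1$-Lipschitz.

Let $\cQ$ be the family of closed dyadic squares that meet $B_{\kappa-2}$ and satisfy $\ell_Q^2\leq\lambda^{-1-\tau}$. For $Q\in\cQ$, choose a maximum point $y_Q$ of $|G|$ on $Q$ and put
\begin{gather*}
\theta_Q=\fint_Q\min\Bigl(\frac{r_G}{\ell_Q},\frac{\ell_Q}{r_G}\Bigr),\qquad
\xi_Q=1+\Bigl(\fint_{C_1Q}\frac{w^2}{|G|^2}\Bigr)^{1/2},\qquad
t_Q=\delta\ell_Q^2\,\xi_Q\frac{|G(y_Q)|}{|u(y_Q)|},\\
m_Q=M\bigl(\lambda^2\ell_Q^4+\theta_Q\,\xi_Q^N\min(1,t_Q^2)\bigr),\qquad
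l_Q=\log\frac{10\kappa}{\ell_Q+\dist(x_*,Q)}\geq1 .
\end{gather*}
Here $0/0=0$, and the constants $C_1$, $N$, which depend only on $\Lambda$, are specified in Section~\ref{ssec:good}.

\begin{lem}\label{lem:random}
There is $a\in\RR^n$ with $|a|\leq2\sqrt n$ and $\sum_{Q\in\cQ}m_Ql_Q\leq C_ME$.
\end{lem}

\begin{proof}
Let $a$ be a standard Gaussian vector. Fix $Q$ with $G(y_Q)\neq0$, put $e=G(y_Q)/|G(y_Q)|$, and write $a=a_1e+a'$ with $a'\perp e$. Let $\xi_Q'$ be defined as $\xi_Q$ with $a'$ in place of $a$. By \eqref{eq:ineq}, we have $\xi_Q\leq(1+|a_1|)\xi'_Q$. Moreover, $\xi_Q'$ is independent of $a_1$, and its moments are bounded independently of $Q$ and $n$, because the corresponding quotient $w/|G|$ is at each point a centered Gaussian of variance at most $1$. Thus
\[
\mathbb E\bigl[\xi_Q^N\min(1,t_Q^2)\bigr]\leq C\,\mathbb E\Bigl[(1+|a_1|)^{N+2}\min\Bigl(1,\frac{\delta^2\ell_Q^4}{a_1^2}\Bigr)\Bigr]\leq C\delta\ell_Q^2 .
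\]
For $x\in Q$ we have $l_Q\leq\log(20\kappa/|x-x_*|)$. Summing geometric series over the dyadic scales at each point $x$ and then integrating in $x$, we obtain
\[
\sum_Q\theta_Q\ell_Q^2l_Q\leq C\quad\text{and}\quad\sum_Q\lambda^2\ell_Q^4l_Q\leq C\lambda^{1-\tau}.
\]
The claim follows from Markov's inequality.
\end{proof}

We fix this $a$. Where $p=\nabla u$ is defined and non-zero, put
\[
\tilde A=\frac{Ap\otimes Ap+p^\perp\otimes p^\perp}{Ap\cdot p},
\]
and let $\tilde A=I$ elsewhere. Then $\tilde A\nabla u=A\nabla u$, $\det\tilde A=1$ and $\operatorname{tr}\tilde A\leq K$. By the measurable Riemann mapping theorem, there is a map $\Phi$ as above with $D\Phi\,\tilde A\,D\Phi^{T}=(\det D\Phi)I$; see \cite[Chapters 5 and 16]{AIM}. Writing $\hat u=u\circ\Phi^{-1}$, and similarly for other functions, we have
\begin{equation}\label{eq:poisson}
\Delta\hat u=g:=(\delta\hat w-\hat q\hat u)\det D\Phi^{-1}\quad\text{in }B_{8R_0}.
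\end{equation}
Let $z_*=\Phi(x_*)\in\cC$ and $s_Q=\diam\Phi(Q)$. We pick a point $z_Q\in\Phi(Q)$, in $\cA$ whenever possible.

\subsection{The weight and its local scale}
Choose a dyadic number $\ell_1$ with $\ell_1^2\approx\lambda^{-1-2\tau}$. Let $\cQ_1\subset\cQ$ consist of the squares of side $\ell_1$ whose images meet $\cA$. We consider weights $\psi=-k\log|z|+\varphi$ with
\[
\varphi=\lambda^{9/10}|z|^2+\sum_{Q\in\cQ,\ \ell_Q\geq\ell_{\min}}m_Q\varphi_Q+C_0\sum_{Q\in\cQ_1}\epsilon_Q\varphi_Q,\qquad\varphi_Q=\log(s_Q^2+|z-z_Q|^2),
\]
where $\ell_{\min}>0$ and $\epsilon_Q\in[0,1]$. They are smooth and subharmonic away from the origin. The function
\[
\Delta\varphi_Q=\frac{4s_Q^2}{(s_Q^2+|z-z_Q|^2)^2}
\]
has mass $2\pi$ on $B(z_Q,s_Q)$. The last sum in $\varphi$ serves to make $\psi$ steep at the scale $\ell_1$.

\begin{lem}\label{lem:weight}
For every $\ell_{\min}$, the $\epsilon_Q$ can be chosen such that
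\begin{equation}\label{eq:phi}
\varphi\leq C_ME\ \text{ on }B_{8R_0},\qquad\varphi(z_*)\geq-C_ME,
\end{equation}
and such that there is a $\frac1{100}$-Lipschitz function $s$ on $\cA$ with the following properties. Writing
\[
D_z=B(z,s(z)),\quad P_z=\Phi^{-1}(D_z),\quad\Psi(z)=\psi^*(z,s(z)),
\]
we have $s(z)\leq C_M|z|/M'$, $\diam P_z\leq C\ell_1$, and
\begin{align}
\psi^*(z,16s(z))&\leq\Psi(z)+13,\label{eq:flat}\\
\psi^*(z,t)&\geq\Psi(z)+4\log\frac t{s(z)}-C,\quad s(z)\leq t\leq|z|/10.\label{eq:steep}
\end{align}
Moreover, $s$ has a positive lower bound that does not depend on $\ell_{\min}$.
\end{lem}

Note that \eqref{eq:steep} holds for all $0<t\leq|z|/10$ if $\Psi(z)$ is replaced by $\psi(z)$.

\begin{proof}
\emph{Step 1: choice of the $\epsilon_Q$.} Put $\epsilon_Q=1$ if $|z_Q|<\lambda^{-\beta}$. For the other $Q\in\cQ_1$, we have $s_Q\leq C\lambda^{-1/(2K)}\leq|z_Q|/200$, and
\[
\gamma_Q=\psi^*(z_Q,16s_Q)-\psi^*(z_Q,s_Q)
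\]
depends continuously on the coefficients. By Brouwer's theorem, we can arrange that
\[
\epsilon_Q=\min\bigl(1,(1+16\log2-\gamma_Q)_+\bigr)
\]
for all these $Q$. Call $Q\in\cQ_1$ \emph{active} if $\epsilon_Q>0$. We claim that
\begin{equation}\label{eq:active}
\#\{Q\text{ active}\}\leq C_M\lambda^{1-2\tau}.
\end{equation}

The images of the squares in $\cQ_1$ with $|z_Q|<\lambda^{-\beta}$ have total area at most $C\lambda^{-2\beta}$. Those with $s_Q\leq\lambda^{-3/5}$ have total area at most $C\lambda^{1+2\tau-6/5}\leq C\lambda^{-1/10}$. Any other active square has $\gamma_Q\leq13$. Since $|\Phi(Q)|\approx s_Q^2$, Lemma~\ref{lem:riesz} shows that $|\nabla\psi|\leq C\lambda^{3/5}$ on half of its image.

We cover these images by non-overlapping squares $Q_0\subset B_{8R_0}$ of side $\lambda^{-\beta}/10$, at distance at least $\lambda^{-\beta}/2$ from the origin. On each of them, $\Delta\psi\geq\lambda^{9/10}$ and $\fint_{Q_0}|\nabla\psi|\leq C_M\lambda^{1+2\tau+\beta}$. By Lemma~\ref{lem:sublevel}, the images have total area at most
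\[
C_M\bigl(\lambda^{3/5-9/5+1+2\tau+3\beta}\bigr)^\varepsilon\leq C_M\lambda^{-\varepsilon/10}.
\]
Altogether, the images of the active squares have area at most $C_M\lambda^{-c_0}$. The squares themselves therefore have area at most $C_M\lambda^{-4\tau}$, which proves \eqref{eq:active}.

The coefficients in $\varphi$ thus add up to at most $C_ME$. We also have $\varphi_Q(z_*)\geq-Cl_Q$, and $l_Q\leq C\log\lambda$ on $\cQ_1$. Together with Lemma~\ref{lem:random}, this gives \eqref{eq:phi}.

\emph{Step 2: the scale.} For $z\in\cA$, the function $\psi^*(z,t)$ is convex in $\log t$ for $t<|z|$. Define
\[
\sigma(z)=\inf\{t>0:\psi^*(z,2t)\geq\psi^*(z,t)+4\log2\},\qquad s(z)=\frac1{100}\inf_{z'\in\cA}\bigl(\sigma(z')+|z-z'|\bigr).
\]
If $t\leq|z|/100$ and $8t<\sigma(z)$, then Lemma~\ref{lem:riesz} and the bound $\fint_{B(z,t)}|\nabla\varphi|\leq C_ME/t$ give $k/|z|\leq C_ME/t$. Hence $\sigma(z)\leq C_M|z|/M'$.

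Since $100s\leq\sigma$, we obtain \eqref{eq:flat}. It suffices to prove \eqref{eq:steep} for $t\geq800s(z)$. Take $z'$ with $\sigma(z')+|z-z'|\leq200s(z)$. By convexity,
\[
\psi^*(z,t)\geq\psi^*(z',t/2)\geq\psi^*(z',400s(z))+4\log\frac t{800s(z)}\geq\Psi(z)+4\log\frac t{800s(z)} .
\]

Next, let $z\in\cA\cap\Phi(Q)$ with $Q\in\cQ_1$, and suppose that $s(z)>s_Q$. Lemma~\ref{lem:riesz} on $D_z$ excludes $\epsilon_Q=1$. Then $\gamma_Q>16\log2$, so $\sigma(z_Q)\leq8s_Q$ and $s(z)\leq9s_Q/100$, a contradiction. Thus $s(z)\leq s_Q$, and $\diam P_z\leq C\ell_1$ by \eqref{eq:qs}.

Finally, the maximum of $\varphi_Q$ on $\overline B(z,2t)$ exceeds its mean on $\partial B(z,t)$ by at most $C\min(1,t/s_Q)$. As $\sum_{\cQ}m_Q<\infty$, dominated convergence shows that $\psi^*(z,2t)-\psi^*(z,t)\to0$ as $t\to0$, uniformly in $z\in\cA$, $\ell_{\min}$ and the $\epsilon_Q$. This gives the lower bound on $s$.
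\end{proof}

We take $M'$ so large that $s(z)/|z|$ is as small as needed below. By \eqref{eq:flat} and \eqref{eq:qs},
\begin{equation}\label{eq:comp}
s(\zeta)\approx s(z),\quad|P_\zeta|\approx|P_z|,\quad|\Psi(\zeta)-\Psi(z)|\leq C\qquad\text{for }\zeta\in\cA\cap10D_z .
\end{equation}
The weight may be very irregular a little further away from $D_z$. The following local estimate is insensitive to this.

\begin{lem}\label{lem:local}
Let $z\in\cC$ and $s=s(z)$. Let $0\leq v\leq1$ be Lipschitz continuous with support in $\cA$, and suppose that $v$ takes the value $1$ on every circle $\partial B(z,t)$, $2s\leq t\leq3s$. Then
\[
\int|\nabla v|^2e^{2\psi}\frac{s^4}{(s+|\zeta-z|)^4}\dd\zeta\geq c\,e^{2\Psi(z)} .
\]
\end{lem}

\begin{proof}
We translate and rescale so that $D_z=B_1$, and put $\psi_1=\psi-\Psi(z)-2\log^+|\zeta|$. We have to bound $I=\int|\nabla v|^2e^{2\psi_1}$ from below. Near the support of $v$, the negative part of $\Delta\psi_1$ has mass at most $4\pi$ and is carried by $\partial B_1$, where $\psi_1\leq0$. For non-negative, non-decreasing and convex $F\in C^{1,1}_{\rm loc}$, evaluated at $\psi_1$, we have
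\[
|\nabla(vF)|^2\leq F^2|\nabla v|^2+\nabla\psi_1\cdot\nabla(v^2FF'),
\]
and therefore
\[
\int|\nabla(vF)|^2\leq\int F^2|\nabla v|^2+4\pi F(0)F'(0).
\]
Let $p\geq1$ and suppose that $I\leq e^{-2p}/p$. Then $v_1=ve^{\psi_1}$ and $v_2=v(1+\psi_1/p)_+^2$ have Dirichlet integrals at most $C$ and $C/p$, respectively.

Let $R\geq3$. If a function has Dirichlet integral $\mathcal D$, its means on the circles $\partial B_t$, $1\leq t\leq2R$, differ by at most $C\sqrt{\mathcal D\log R}$. Its oscillation on $\partial B_t$ is at most $C\sqrt{\mathcal D}$ for nine tenths of the radii in each of the intervals $[2,3]$ and $[R,2R]$.

Now $v_1\leq1$ on $\partial B_1$, and Lemma~\ref{lem:riesz} gives $\max_{\partial B_t}v_2\geq1-C/p$ for half of the $t\in[2,3]$. If $p\geq C\log R$, there is consequently $t\in[R,2R]$ such that $v_1\leq C\sqrt{\log R}$ and $v_2\geq1/2$ on all of $\partial B_t$. On this circle,
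\[
e^{\psi_1}\leq C\sqrt{\log R}\,(1+|\psi_1|)^2 .
\]
On the other hand, $\max_{\partial B_t}\psi_1\geq2\log R-C$ by \eqref{eq:steep}. This is a contradiction once $R$, and then $p$, are fixed as large constants.
\end{proof}

\subsection{Good and bad points}\label{ssec:good}
For $z\in\cA$, we measure the source in \eqref{eq:poisson} by
\[
b(z)=\lambda\sup_{P_z}|u|+\delta\sup_{P_z}|G|+\delta\Bigl(\fint_{P_z}w^2\Bigr)^{1/2},\qquad S(z)=|P_z|\,b(z),\qquad Y(z)=\frac{e^{\Psi(z)}S(z)}{s(z)} .
\]
Let $\mathrm d\nu=s^{-2}\dd z$ and $\cI=\int_\cA Y^2\dd\nu<\infty$. A point $\zeta'\in D_z$ belongs to $D_\zeta$ for every $\zeta\in B(\zeta',s(z)/2)$. With \eqref{eq:comp}, this gives
\begin{equation}\label{eq:mean}
Y(z)^2\leq C\int_{2D_z}Y^2\dd\nu\quad\text{whenever }2D_z\subset\cA .
\end{equation}

Since $g$ need not be square integrable, we smooth it at the scale $s$. The function $\Gamma(z)=\frac1{2\pi}\bigl(\log\frac1{|z|}-\frac{1-|z|^2}2\bigr)\mathbf 1_{B_1}(z)$ has Laplacian $\pi^{-1}\mathbf 1_{B_1}$ minus the Dirac mass at $0$. Put
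\[
\tilde u(z)=\hat u(z)+\int_\cA\Gamma\Bigl(\frac{2(z-\zeta)}{s(\zeta)}\Bigr)g(\zeta)\dd\zeta .
\]
Only $\zeta\in D_z$ contribute to the integral. By \eqref{eq:qs}, the mean of $\log^2(s(z)/|z-\Phi(x)|)$ over $x\in P_z$ is bounded. Hence, in the interior of $\cA$,
\begin{equation}\label{eq:smooth}
|\tilde u-\hat u|\leq CS\quad\text{and}\quad|\Delta\tilde u|\leq CS/s^2 .
\end{equation}
In particular, $\tilde u$ is locally in $H^2\cap C^1$ there. Fix a smooth cutoff $\chi$ supported in $\{r_0\leq|z|\leq5R_0\}$, equal to $1$ on $\{2r_0\leq|z|\leq4R_0\}$, and with $|\nabla^j\chi|\leq C|z|^{-j}$ for $j\leq2$.

The kernel
\[
\mathsf k(z,\zeta)=\frac{s(\zeta)^2s(z)^4}{(s(z)+|z-\zeta|)^6}
\]
satisfies $\int_\cA\mathsf k(z,\zeta)\dd\nu(z)\leq C_*$ with an absolute constant $C_*$, because $2(s(z)+|z-\zeta|)\geq s(\zeta)+|z-\zeta|$. We call $z\in\cC$ \emph{good} if
\[
\int_\cA\mathsf k(z,\zeta)Y(\zeta)^2\dd\nu(\zeta)<2C_*Y(z)^2,
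\]
and \emph{bad} otherwise. By Fubini's theorem,
\begin{equation}\label{eq:bad}
\int_{\rm bad}Y^2\dd\nu\leq\cI/2 .
\end{equation}

\begin{lem}\label{lem:good}
Let $z$ be good. Then $b\leq Cb(z)$ on $4D_z$. Moreover, if $R\geq2$ and $Rs(z)\leq|z|/10$, then $\inf_{RD_z}b\leq Cb(z)/R$.
\end{lem}

\begin{proof}
For $|\zeta-z|\leq|z|/10$, we have $\mathsf k(z,\cdot)\geq c\,\mathsf k(z,\zeta)$ on $2D_\zeta$. So \eqref{eq:mean} yields
\[
e^{\Psi(\zeta)}S(\zeta)\leq C\bigl(1+|z-\zeta|/s(z)\bigr)^3e^{\Psi(z)}S(z).
\]
The first claim follows from \eqref{eq:comp}.

For the second, put $h=Rs(z)$ and assume that $b_*=\inf_{RD_z}b>0$. For $\zeta\in RD_z$, \eqref{eq:qs} gives $|P_\zeta|\geq c(s(\zeta)/h)^{2K}|P_z|$, and hence
\[
e^{\psi(\zeta)}(s(\zeta)/h)^{2K}\leq\Theta:=CR^3e^{\Psi(z)}b(z)/b_* .
\]
Let $y(t)=\psi^*(z,t)-\log\Theta$ and $h/2\leq t<t'<h$. At a maximum point $\zeta$ of $\psi$ on $\overline B(z,t)$, we have $\log(s(\zeta)/h)\leq-y(t)/(2K)$. Applying \eqref{eq:steep} at $\zeta$ with radius $t'-t$, we get
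\[
y(t')\geq\Bigl(1+\frac2K\Bigr)y(t)+4\log\frac{t'-t}h-C .
\]
We iterate this along $t_j=(1-2^{-j})h$, $j\geq1$. Since $y$ is bounded, it follows that
\[
y(h/2)\leq C\sum_{j\geq1}j(1+2/K)^{-j}\leq C .
\]
By \eqref{eq:steep} at $z$, this means $\Theta\geq cR^4e^{\Psi(z)}$, which is the claim.
\end{proof}

We now attach a square to each good point $z$. Let $x$ be a maximum point of $|G|$ on $\overline P_z$. Let $\ell$ be the largest dyadic number with $\Phi(B(x,2\ell))\subset2D_z$, and let $Q=Q(z)$ be a dyadic square of side $\ell$ containing $x$. By \eqref{eq:qs},
\begin{equation}\label{eq:Q}
s_Q\approx s(z),\quad z_Q\in2D_z,\quad|P_z|\approx\ell^2,\quad\Phi^{-1}(RD_z)\subset C_1R^KQ\quad(R\geq1),
\end{equation}
and this defines $C_1$. Since $\ell\leq C\ell_1$, we have $Q\in\cQ$. Using the last assertion of Lemma~\ref{lem:weight}, we fix $\ell_{\min}$ so small that always $\ell\geq\ell_{\min}$.

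\begin{lem}\label{lem:key}
If $M$ is large enough, then for every good $z$ and $Q=Q(z)$,
\[
Y(z)^2\leq\frac CM\,m_Q\int\Delta\varphi_Q\,|\nabla(\chi\tilde u)|^2e^{2\psi}.
\]
\end{lem}

\begin{proof}
Let $U=\sup_{2D_z}|\hat u|$ and $t=S(z)/U\in(0,\infty]$. We first show that
\begin{equation}\label{eq:t}
M\min(1,t^2)\leq Cm_Q .
\end{equation}
If $b(z)\leq2\lambda\sup_{P_z}|u|$, then $t\leq C\lambda\ell^2$, and \eqref{eq:t} is clear.

Otherwise, $0<b(z)\leq C\delta\xi_Q|G(x)|$. Since $|G(x)|\leq|G(y_Q)|$ and $U\geq|u(y_Q)|$, we get $t\leq Ct_Q$. It remains to show that $\theta_Q\geq c\xi_Q^{-N}$, that is, that $\ell$ is essentially the scale $r_G(x)$.

The first part of Lemma~\ref{lem:good} gives $|G|\leq C\xi_Q|G(x)|$ on $B(x,2\ell)$, a disc that does not contain $0$. We have $|LG|\leq2\lambda|G|$ and $\lambda\ell^2\leq1$. The interior H\"older estimate, applied to $e\cdot G$ for all unit vectors $e$, therefore gives
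\[
|G(y)-G(x)|\leq C\xi_Q|G(x)|\,(|y-x|/\ell)^\alpha,\quad|y-x|\leq\ell,
\]
with $\alpha=\alpha(\Lambda)>0$. Thus $r_G(x)\geq c\xi_Q^{-1/\alpha}\ell$.

For the opposite bound, let $R=C\xi_Q$ with a large $C$. If $Rs(z)\leq|z|/10$, the second part of Lemma~\ref{lem:good} provides a point of $RD_z$ where $|\hat G|<|G(x)|/2$. If not, then $0\in10RD_z$. In both cases, \eqref{eq:Q} gives $r_G(x)\leq C\xi_Q^K\ell$. As $r_G$ is $1$-Lipschitz, we conclude that $\theta_Q\geq c\xi_Q^{-N}$ with $N=K+3/\alpha$. This proves \eqref{eq:t}.

By \eqref{eq:Q}, \eqref{eq:flat} and Lemma~\ref{lem:riesz}, we have $m_Q\leq C\int_{4D_z}\Delta\psi\leq C$. For large $M$, \eqref{eq:t} therefore implies
\[
t^2\leq Cm_Q/M\leq C/M .
\]
By \eqref{eq:smooth} and Lemma~\ref{lem:good}, $|\tilde u-\hat u|+s(z)^2|\Delta\tilde u|\leq CtU$ on $4D_z$. For large $M$, the maximum principle then shows that $\max|\tilde u|\geq U/2$ on each circle centered at $z$ with radius in $[2s(z),3s(z)]$. Lemma~\ref{lem:local} with $v=\min(1,2|\chi\tilde u|/U)$ gives
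\[
\frac{U^2e^{2\Psi(z)}}{s(z)^2}\leq C\int\Delta\varphi_Q\,|\nabla(\chi\tilde u)|^2e^{2\psi}.
\]
Multiplying by $t^2$ ends the proof.
\end{proof}

\subsection{Conclusion of Theorem~\ref{thm:main}}
Put
\[
\cB=(r_0/4)^{-2k-4}\sup_{B_r}|G|^2+(2R_0)^{-2k}.
\]
We have $S(z)\leq C\lambda\sqrt n\sup_{P_z}|G|$, and $P_z\subset B_r$ when $|z|\leq3r_0$. By \eqref{eq:steep},
\[
e^{2\Psi(z)}s(z)^{-4}\leq C|z|^{-4}e^{2\psi^*(z,|z|/10)} .
\]
With \eqref{eq:phi}, this shows that
\begin{equation}\label{eq:edge}
\int_{\cA\setminus\cC}Y^2\dd\nu\leq e^{C_ME}\cB .
\end{equation}

On each of the two components of $\cA\setminus\cC$, both $\sup|\tilde u|$ and $\int|\Delta\tilde u|$ are bounded by $C\lambda\sqrt n$ times $\sup_{B_r}|G|$ (inner component) or $1$ (outer component). Caccioppoli's inequality then gives $\int|[\Delta,\chi]\tilde u|^2e^{2\psi}\leq e^{C_ME}\cB$. Hence \eqref{eq:carleman} and \eqref{eq:smooth} yield
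\[
\int\Delta\psi\,|\nabla(\chi\tilde u)|^2e^{2\psi}\leq C\cI+e^{C_ME}\cB .
\]

For each $Q$, the points $z$ satisfying the first two relations in \eqref{eq:Q} form a set of $\nu$-measure at most $C$. Moreover, $\sum_{\ell_Q\geq\ell_{\min}}m_Q\Delta\varphi_Q\leq\Delta\psi$. Integrating Lemma~\ref{lem:key} over the good points and adding \eqref{eq:bad} and \eqref{eq:edge}, we obtain
\[
\cI\leq\Bigl(\frac12+\frac CM\Bigr)\cI+e^{C_ME}\cB .
\]
We now fix $M$ so large that this implies $\cI\leq e^{C_ME}\cB$.

It remains to bound $\cI$ from below. By \eqref{eq:steep} at $z_*$ with $t=|z_*|/\lambda$, together with \eqref{eq:phi} and $k\leq\lambda$, we have $s(z_*)\geq e^{-C_ME}|z_*|$. Also $|P_{z_*}|\geq cs(z_*)^{2K}$ and $b(z_*)\geq e^{-\cN}$. Therefore,
\[
Y(z_*)\geq e^{-C_ME}|z_*|^{2K-k}\geq e^{-C_ME}R_0^{-k}.
\]
Since $Y(z_*)^2\leq C\cI$ by \eqref{eq:mean}, we arrive at
\[
1\leq e^{C_ME}\Bigl((4R_0/r_0)^{2k+4}\sup_{B_r}|G|^2+4^{-k}\Bigr).
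\]
Recall that $k=M'E$ and $r_0=cr^K$. For large $M'$, the last term contributes at most $1/2$, and \eqref{eq:main} follows.\qed

\section{Proof of the applications}\label{sec:appl}

\subsection{Unique continuation and decay at infinity}
\begin{proof}[Proof of Corollary~\ref{cor:ucp}]
$(i)$ The function $G=(\operatorname{Re}u,\operatorname{Im}u)$ is locally bounded and locally satisfies \eqref{eq:ineq} with $q=0$. If it vanishes to infinite order at $x_0$, the rescaled Theorem~\ref{thm:main} shows that $G=0$ on $B(x_0,h)$ whenever $\overline B(x_0,\kappa h)\subset\Omega$. The set of zeros of infinite order is thus open and closed in $\Omega$.

$(ii)$ Apply Theorem~\ref{thm:main} to $G(x+2|x|\,\cdot\,)$ with $r=1/(2|x|)$. The parameters $\delta$ and $\lambda$ are multiplied by $4|x|^2$, while $\cN$ stays bounded as $|x|\to\infty$.
\end{proof}

\subsection{Absolute continuity}
We use Kuchment's principle that an eigenvalue of a periodic operator produces a superexponentially decaying solution \cite[Section~4.1]{Ku1}. Since we need a precise rate for rough coefficients, we give the argument.

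\begin{proof}[Proof of Theorem~\ref{thm:ac}]
After a linear change of variables, the lattice is $\mathbb Z^2$. Constants may now depend on $H$, on the eigenvalue and on the exponents chosen below. The Floquet fibers of $H$ form an analytic family with compact resolvents, so $H$ has no singular continuous spectrum \cite{FS}. Suppose that $\mu$ is an eigenvalue. Then, for all $k$ in a subset of $\RR^2$ of positive measure, there is a non-zero $\phi\in H^1(\TT^2)$ with
\begin{equation}\label{eq:fiber}
\int_{\TT^2}A(\nabla+ik)\phi\cdot(\nabla-ik)\bar v+(V-\mu\varrho)\phi\bar v=0,\quad v\in H^1(\TT^2).
\end{equation}

Equip $H^1(\TT^2)$ with the inner product $\int A\nabla\phi\cdot\nabla\bar v+\phi\bar v$. We introduce $k\phi\in L^2(\TT^2;\CC^2)$ as a second unknown in the term that is quadratic in $k$. For $k\in\CC^2$, equation \eqref{eq:fiber} then becomes $(I+\cK(k))(\phi,k\phi)=0$ on $H^1\oplus L^2$, where $\cK(k)$ is affine in $k$. Each block of $\cK(k)$ is a sum of terms having the embedding $H^1\to L^2$, or its adjoint, as a factor. This embedding has singular values $O(j^{-1/2})$. Hence the Schatten norms satisfy $\|\cK(k)\|_p\leq C(1+|k|)$ for every $p>2$.

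Choose $2<p<p_1<3$ with $p_1/(p_1-1)>2-2\tau$. By \cite[Section~XI.9]{DS}, the function $\det_3(I+T)(I+T)^{-1}$ extends analytically to all $T$ in the Schatten class of order $p$, and its norm is at most $\exp(C(1+\|T\|_p^p))$. The entire function $\det_3(I+\cK(k))$ vanishes on a real set of positive measure, hence identically. So $I+\cK(k)$ is never surjective.

Expand
\[
{\det}_3(I+\zeta\cK(k))\,(I+\zeta\cK(k))^{-1}=\sum_{j\geq0}(\zeta-1)^j\mathcal R_j(k).
\]
The left-hand side equals $I$ at $\zeta=0$, so there is a first $j$ with $\mathcal R_j\not\equiv0$. Then $(I+\cK(k))\mathcal R_j(k)$ is a multiple of the identity, and must be zero. Applying $\mathcal R_j$ to a suitable vector and using Cauchy's estimates, we obtain an entire family $\phi_k\not\equiv0$ of solutions to \eqref{eq:fiber} with $\|\phi_k\|_{H^1}\leq Ce^{C|k|^p}$.

By \cite[Chapter~IV]{GS}, there is an entire $h\not\equiv0$ on $\CC^2$ with
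\[
|h(k)|\leq C\exp\bigl(-|\operatorname{Re}k|^{p_1}+C|\operatorname{Im}k|^{p_1}\bigr).
\]
For $y\in\RR^2$, the function
\[
u(x)=\int_{\RR^2}e^{ik\cdot(x+y)}\phi_k(x)h(k)\dd k
\]
solves $Lu+(\mu\varrho-V)u=0$. By Fourier uniqueness, it is non-zero for some $y$. Shifting the contour to $\RR^2+itx_0/|x_0|$ with $t\geq1$ gives $\|u\|_{L^2(B(x_0,2))}\leq C\exp(-t|x_0|+Ct^{p_1})$. Optimizing in $t$ and using local boundedness, we find
\[
|u(x)|\leq C\exp\bigl(-c|x|^{p_1/(p_1-1)}\bigr).
\]
This contradicts Corollary~\ref{cor:ucp}\,$(ii)$ for $G=(\operatorname{Re}u,\operatorname{Im}u)$ and $\delta=0$.
\end{proof}

\subsection{The spectral inequality}
\begin{proof}[Proof of Theorem~\ref{thm:spec}]
Constants may depend on $\Omega$ and $\omega$, and $L^2$-norms carry the weight $\varrho$. It suffices to consider large $\lambda$ and real $f\in\cE_\lambda(H)$ with $\|f\|_{L^2(\Omega)}=1$. Put $G_j=(H/2\lambda)^jf$, so that $\|G_j\|_{L^2(\Omega)}\leq2^{-j}$. The function $G=(G_j)_{j\geq0}$ takes values in a subspace of $\ell^2$ of dimension $n\leq\dim\cE_\lambda(H)\leq C\lambda$, and it satisfies $|LG|\leq2\Lambda\lambda|G|$.

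Near a boundary point, we flatten $\partial\Omega$ by a bi-Lipschitz map and extend $G$ by odd or even reflection. This preserves \eqref{eq:L} and the differential inequality, up to constants. On small discs in these charts and in the interior, Theorem~\ref{thm:main} with $r=1/2$ gives
\[
\sup_{B(x,2h)}|G|\leq e^{C\lambda}\Bigl(\sup_{B(x,h)}|G|\Bigr)^{c}\Bigl(\sup_\Omega|G|\Bigr)^{1-c}.
\]
Fix a disc $B$ with $3B\subset\omega$. A finite chain of discs, followed by local boundedness for the subsolution $|G|$, yields
\[
c\leq\sup_\Omega|G|\leq e^{C\lambda}\|G\|_{L^2(2B)} .
\]
Hence $\|G_j\|_{L^2(2B)}\geq e^{-C\lambda}$ for some $j\leq C\lambda$.

The function $F(\zeta)=\log\|e^{-\zeta H}f\|_{L^2(2B)}$ is subharmonic, and $F\leq2\lambda$ on $B_2$. Cauchy's estimate gives $\sup_{B_1}F\geq-C\lambda$. Let $T=\lambda^{-2}$. The harmonic measure of $[0,T]$ in $B_2\setminus[0,T]$ is at least $c/\log\lambda$ on $B_1$. So there is $t\in(0,T]$ with $F(t)\geq-C\lambda\log\lambda$. Splitting $f=f\mathbf 1_\omega+f\mathbf 1_{\Omega\setminus\omega}$ and using the Davies--Gaffney estimate for the second term, we get
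\[
e^{-C\lambda\log\lambda}\leq\|e^{-tH}f\|_{L^2(2B)}\leq\|f\|_{L^2(\omega)}+e^{-c\lambda^2}.
\]
The last term is negligible for large $\lambda$.
\end{proof}

\appendix
\section{A sublevel set estimate for the gradient}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:sublevel}]
We may assume that $m=1$ and that $Z=\{z\in Q_0:|\nabla\psi|\leq t\}$ has positive measure. For dyadic subsquares $Q$ of $Q_0$, put
\[
F(Q)=\frac{|Z\cap Q|}{|Q|},\qquad O(Q)=\fint_Q|\nabla\psi|,\qquad\Theta(Q)=F(Q)\Bigl(\frac{\ell_Q^2}{O(Q)}\Bigr)^\varepsilon .
\]
Integrating against a cutoff gives $\int_{\frac34Q}\Delta\psi\leq C\ell_QO(Q)$, so that $\ell_Q\leq CO(Q)$. Thus $\Theta(Q)\to0$ as $\ell_Q\to0$, and $\Theta$ attains its maximum at some $Q$. It suffices to prove $O(Q)\leq Ct$, since then $\Theta(Q_0)\leq\Theta(Q)\leq(Ct)^\varepsilon$.

Only subharmonicity is used from here on. We may therefore normalize $\ell_Q=O(Q)=1$, and we have to show that $t\geq c$. By maximality, every dyadic $Q'\subset Q$ satisfies
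\begin{equation}\label{eq:frost}
F(Q')\leq F(Q)\bigl(O(Q')/\ell_{Q'}^2\bigr)^\varepsilon\leq F(Q)\,\ell_{Q'}^{-4\varepsilon}.
\end{equation}
The number $F(Q)$ is the average of the $F(Q')$ over the $4^j$ squares of side $2^{-j}$. It follows that each of them has
\begin{equation}\label{eq:equi}
F(Q')\geq(1-b_j\varepsilon)F(Q),
\end{equation}
where $b_j$ depends only on $j$. For $j=2$ and small $\varepsilon$, \eqref{eq:frost} and \eqref{eq:equi} give $O(Q')\geq c$ with $c$ independent of $\varepsilon$. In particular, $\fint_{\frac12Q}|\nabla\psi|\geq c$.

Let $\mu$ be the restriction of $\Delta\psi$ to $\frac34Q$; its mass is at most $C$. On $\frac12Q$, the function $\psi$ is the logarithmic potential of $\mu$ plus a harmonic function with bounded second derivatives. Let $Q'\subset\frac12Q$ be dyadic with side $l=2^{-j}$ and center $z'$. There is a constant vector $p$ such that, for $z\in Q'$,
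\[
|\nabla\psi(z)-p|\leq C\int_{3Q'}\frac{\mathrm d\mu(\zeta)}{|z-\zeta|}+Ce_{Q'},\qquad e_{Q'}=l\Bigl(1+\int\frac{\mathrm d\mu(\zeta)}{(l+|z'-\zeta|)^2}\Bigr).
\]

If $\varepsilon$ is small in terms of $j$, then \eqref{eq:frost} and \eqref{eq:equi} imply
\[
|Z\cap Q''|\leq4(\ell_{Q''}/l)^{3/2}|Z\cap Q'|\quad\text{for all dyadic }Q''\subset Q' .
\]
Consequently, for every $\zeta$, the mean of $|z-\zeta|^{-1}$ over $z\in Z\cap Q'$ is at most $C/l$, as is its mean over $Q'$. The mean of $|\nabla\psi-p|$ over either set is therefore at most $Ce_{Q'}$. The first bound gives $|p|\leq t+Ce_{Q'}$, and the second then gives $O(Q')\leq t+Ce_{Q'}$.

Averaging over $Q'\subset\frac12Q$, we obtain $c\leq t+Cl\log(1/l)$. We fix $j$ large and then $\varepsilon$ small, and conclude that $t\geq c/2$.
\end{proof}

\end{document}
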